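\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\w}{\omega}

\begin{document}

\title{Non-squeezing for symplectic homeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A homeomorphism is called symplectic if, near each point, it is a uniform limit of symplectic embeddings. We prove that this local condition implies global rigidity. In every dimension, symplectic homeomorphisms obey Gromov's non-squeezing theorem and his two-ball theorem. On a star-shaped domain, they preserve the Floer barcode of every compactly supported Hamiltonian and the spectral capacity of every open subset.

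The proof does not patch the local approximations of the homeomorphism. It transports Hamiltonian flows instead, and controls the resulting Floer cylinders after a projection to the real line. This control depends only on $C^0$ data.
\end{abstract}

\maketitle

\section{Introduction}

Let $U$ and $M$ be symplectic manifolds without boundary, of the same dimension $2n$, and let $h:U\to M$ be a homeomorphism onto an open set. Call $h$ a \emph{global limit} if it is a uniform limit of symplectic embeddings on every relatively compact open subset of $U$. Call it a \emph{topological symplectic embedding} if this holds on some neighborhood of each point, and a \emph{symplectic homeomorphism} if it is also surjective. We obtain four classes of embeddings:
\[
\{\text{symplectic}\}\underset{(1)}{\subset}\{\text{global limits}\}\underset{(2)}{\subset}\{\text{topological symplectic}\}\underset{(3)}{\subset}\{\text{volume-preserving}\}.
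\]
Write $B(a)=\{\pi|z|^2<a\}$ and $Z(a)=\{\pi|z_1|^2<a\}$ for the ball and the cylinder in $\CC^n=\RR^{2n}$. Gromov \cite{Gr85} proved that $B(a)$ embeds symplectically in $Z(A)$ only if $a\le A$. His theorem passes through inclusion (1) by taking limits, and this underlies the $C^0$-rigidity of symplectomorphisms \cite{El87,EH89}.

It is the third class, however, that is defined by a local condition. It is the class studied by Buhovsky and Opshtein \cite{BO16}, and it supplies the transition maps of topological symplectic manifolds \cite{Hu17,CGZ26}. Whether inclusion (2) is an equality for $n\ge2$ is unknown. Cristofaro-Gardiner and Zhang compare the competing definitions in \cite[Section 1]{CGZ26}, and name the behavior of capacities as the advantage of the global one. The local definition gives non-squeezing for very small balls, but capacities are not additive, so this says nothing about a large ball. To our knowledge, the following question has remained open for every $n\ge2$.

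\begin{question}\label{q:main}
Do topological symplectic embeddings satisfy the non-squeezing theorem? Do symplectic homeomorphisms of $\RR^{2n}$ preserve one of the usual symplectic capacities?
\end{question}

We answer both parts affirmatively. Throughout the paper $n\ge2$; in the plane, non-squeezing is a statement about area.

\begin{theorem}\label{t:main}
\leavevmode
\begin{enumerate}[(i)]
\item If there is a topological symplectic embedding $B(a)\to Z(A)$, then $a\le A$.
\item Give $\CP^n$ the Fubini--Study form for which a line has area $A$. If there is a topological symplectic embedding $B(a_1)\sqcup B(a_2)\to\CP^n$, then $a_1+a_2\le A$. In particular, this holds for embeddings into $B(A)$.
\end{enumerate}
\end{theorem}

Thus the Gromov width, defined using topological symplectic embeddings, is a normalized capacity on the category of topological symplectic manifolds.

Much more is preserved. For a compactly supported Hamiltonian $H$ on $U$, let $h_*H$ be the continuous Hamiltonian $H\circ h^{-1}$, extended by zero. A continuous Hamiltonian $F$ has a graded Floer barcode $\cB(F)$ and a spectral invariant $c(F)$; see Section \ref{s:barcodes}. The \emph{spectral capacity} of an open set $V\subset\RR^{2n}$ is the supremum of $c(F)$ over Hamiltonians compactly supported in $V$. Smooth and continuous Hamiltonians give the same supremum.

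\begin{theorem}\label{t:barcode}
Let $U\subset\RR^{2n}$ be open and star-shaped, for instance $U=\RR^{2n}$, and let $h:U\to\RR^{2n}$ be a topological symplectic embedding. Then
\[
\cB(h_*H)=\cB(H)\qquad\text{and}\qquad c(h_*H)=c(H)
\]
for every $H\in C^0_c([0,1]\times U)$. Consequently, $V$ and $h(V)$ have the same spectral capacity for every open $V\subset U$.
\end{theorem}

Behind both theorems is a spectrality statement. We call a closed connected $M$ \emph{monotone} if $\w$ is a positive multiple of $c_1$ on $\pi_2(M)$. This includes the \emph{aspherical} case, where both vanish. The group $\Gamma=\w(\pi_2(M))$ is then discrete.

\begin{theorem}\label{t:spec}
Let $U$ be exact, let $M$ be closed and monotone, and let $h:U\to M$ be a topological symplectic embedding. Suppose that all one-periodic orbits of $H\in C_c^\infty([0,1]\times U)$ are contractible in $U$. Then every finite endpoint of $\cB(h_*H)$ lies in $\Spec(H)+\Gamma$, where $\Spec(H)$ is the action spectrum of $H$ computed in $U$.
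\end{theorem}

\subsection*{Relations to other works}

Our $C^0$ control of Floer cylinders is loosely inspired by an idea of Atallah, Mak and Wu \cite{AMW25}. For a $C^0$-small symplectomorphism $f$ of a rational surface, the almost complex structure $f_*J$ is out of control, but its holomorphic fibration is not. They choose a deformation that is rigid over a prescribed region, and estimate it only after projecting to the base. Our argument bears some resemblance to this scheme. Our approximating flows agree exactly with a smooth model near finitely many points, and elsewhere we estimate only a real-valued projection of each cylinder. No result of \cite{AMW25} is used.

For global limits, Theorems \ref{t:main} and \ref{t:barcode} follow from the smooth theory by approximation. Barcodes of Hamiltonian homeomorphisms were constructed in \cite{LSV21,BHS21}, and Asano and Ike \cite{AI24} developed a counterpart using sheaves. These works start from a globally approximating sequence. Under the local hypothesis, Cristofaro-Gardiner and Zhang \cite{CGZ26} obtain global approximations by bi-Lipschitz maps, which need not be symplectic.

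Several of our tools are standard. Conjugating a Hamiltonian flow by a limit of symplectomorphisms goes back to Oh and M\"uller \cite{OM07}, and is used locally in \cite{HLS15}. We combine it with Banyaga's fragmentation \cite{Ba78}. Lower bounds on crossing energy, and the resulting decompositions of Floer homology in short action windows, appear in \cite{Us09,GG10,He12,GG14}. What we need in addition is a bound that is uniform along a sequence converging only in $C^0$. Deducing invariance from a nowhere dense spectrum is a classical argument \cite{Vi92,HZ94,Sc00}.

\subsection*{Roadmap of the proof}

In Section \ref{s:smooth} we approximate $h_*H$, together with its flow, by smooth Hamiltonians on $M$. Near isolated rest points of $H$, the approximants are exact copies of $H$ and have the right actions and indices. Near the boundary of the support, they may have many further periodic orbits, whose actions we cannot estimate. We must show that these \emph{outer} orbits contribute nothing in the limit.

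To do this, we keep the outer orbits unchanged while deforming the approximant to a uniformly small Hamiltonian, all of whose finite bars are short. During part of the deformation the inner orbits are also uncontrolled. In Section \ref{s:cross} we show that the inner and outer orbits cannot interact below a definite energy. Section \ref{s:proof} carries out the deformation and proves the three theorems. Section \ref{s:further} describes what remains open.

\section{Barcodes of continuous Hamiltonians}\label{s:barcodes}

\subsection{Preliminaries}

Let $M$ be closed and monotone. For a smooth $G:[0,1]\times M\to\RR$, define $X_G$ by $\w(X_G,\cdot)=-dG_t$, and denote its flow by $\psi_G^t$. The product $\psi_G^t\psi_K^t$ is generated by
\begin{equation}\label{e:product}
G_t+K_t\circ(\psi_G^t)^{-1}.
\end{equation}
A one-periodic orbit $x$ with a capping disk $w$ has action $\int_0^1G_t(x(t))\,dt-\int_w\w$. These actions form the set $\Spec(G)$, which is closed and nowhere dense. We normalize the Conley--Zehnder index $\mu$ to be the Morse index at a nondegenerate critical point with small Hessian and constant capping. Recapping by $\alpha\in\pi_2(M)$ lowers the action by $\w(\alpha)$ and the index by $2c_1(\alpha)$.

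On an exact manifold $U$, the action of a contractible orbit does not depend on the capping. For compactly supported $H$, the set $\Spec(H)$ is compact and contains $0$. No component of $U$ is closed, so a compactly supported Hamiltonian is determined by its flow.

A \emph{Hamiltonian family} is a smooth family of diffeomorphisms $\psi^\sigma$, $\sigma\in[0,1]^m$, with $\psi^0=\id$, together with smooth Hamiltonians generating its derivatives in the $m$ parameter directions. It is \emph{supported in} an open set $V$ if these Hamiltonians vanish outside one compact subset of $V$. If $L^\sigma$ is a smooth family of time-dependent Hamiltonians vanishing outside such a subset, and $L^0=0$, then $\sigma\mapsto\psi^1_{L^\sigma}$ is a Hamiltonian family supported in $V$.

\subsection{Results from Floer theory}

We use complex coefficients, and reparametrize time when a periodic Hamiltonian is needed. For nondegenerate $G$, the Floer complex is filtered by action and finite-dimensional in each degree. It is a filtered direct sum of complexes of the forms $\langle y\rangle$ and $\langle y,z:\partial z=y\rangle$ \cite{Bar94,UZ16}. Each summand gives a \emph{bar} of degree $\deg y$, running from the action of $y$ to $+\infty$ or to the action of $z$. These bars form $\cB(G)$.

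In each degree, the bottleneck distance between $\cB(G)$ and $\cB(G')$ is at most $\sup|G-G'|$ \cite{PS16,UZ16}. That is, for any larger number $\epsilon$, one can discard some bars shorter than $2\epsilon$ and match the rest so that endpoints move by less than $\epsilon$. Hence $\cB$ extends to continuous Hamiltonians, with the same estimate. In each degree, the resulting barcodes have finitely many bars longer than any given positive number \cite{LSV21}. We record only the endpoints of bars. For smooth $G$, all finite endpoints lie in $\Spec(G)$. The barcode $\cB(0)$ consists of infinite bars starting in $\Gamma$.

An \emph{endpoint of degree $j$} is the left endpoint of a bar of degree $j$, or the finite right endpoint of a bar of degree $j-1$.

The spectral invariant $c$ of the fundamental class also extends to continuous Hamiltonians. We use the following facts.

\begin{enumerate}[(C1)]
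\item $c$ is monotone and $1$-Lipschitz for the uniform norm, $c(0)=0$, and $c(F)$ is the left endpoint of an infinite bar of degree $2n$ \cite{Sc00,MS12,UZ16}.
\item For a smooth function $b$ on $M$, we have $c(tb)=t\max b$ for all small $t>0$ \cite{Sc00,Us10}.
\item If $M$ is aspherical and a Hamiltonian diffeomorphism of Hofer norm $E$ displaces the support of $F$, then $c(F)\le E$ \cite{FGS05,Us10}.
\item On $\CP^n$ with lines of area $A$, we have $c(F)+c(-F)\le A$ for time-independent $F$ \cite{EP03}.
\end{enumerate}
The last two pass from smooth to continuous $F$ by uniform approximation.

A \emph{window} is a quadruple $q=(a,a',b,b')$ with $a<a'<b<b'$. Let $N_j(F,q)$ be the number of bars of $\cB(F)$ of the following two kinds:
\begin{itemize}
\item degree $j$, left endpoint in $(a',b)$, and right endpoint greater than $b'$;
\item degree $j-1$, left endpoint less than $a$, and right endpoint in $(a',b)$.
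\end{itemize}
We say that $q$ \emph{avoids} a set if none of its four entries belongs to it. If $G$ is nondegenerate and $q$ avoids $\Spec(G)$, inspecting the summands above gives
\begin{equation}\label{e:rank}
N_j(G,q)=\operatorname{rank}\big(HF_j^{(a,b)}(G)\to HF_j^{(a',b')}(G)\big).
\end{equation}

\begin{lemma}\label{l:iso}
Let $F^r$ be a path of continuous Hamiltonians, continuous for the uniform norm. Suppose that a closed set $S$ contains all finite endpoints of all the $\cB(F^r)$.
\begin{enumerate}[(i)]
\item If $q$ avoids $S$, then $N_j(F^r,q)$ is independent of $r$.
\item If $S$ is nowhere dense, then $\cB(F^r)$ and $c(F^r)$ are independent of $r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $\epsilon$ smaller than the distance from the entries of $q$ to $S$, and smaller than half the gaps between them. An $\epsilon$-matching restricts to a bijection between the bars counted by $N_j$. This proves (i). In the same way, the number of bars of degree $j$ containing $[p,p']$ is constant whenever $p<p'$ lie outside $S$. If $S$ is nowhere dense, these numbers determine the barcode, and the continuous function $r\mapsto c(F^r)\in S$ is constant.
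\end{proof}

We note three consequences. First, reparametrizing time preserves the spectrum of a smooth Hamiltonian, so it preserves the barcode of any continuous one.

Second, consider a homotopy of isotopies with fixed endpoints, given by a Hamiltonian family supported in a proper open subset of $M$. The derivative of the action of a fixed point along the homotopy is the value, at time one, of the Hamiltonian in the homotopy direction. That Hamiltonian is constant and vanishes somewhere. Hence the actions and the barcode do not change. The same argument shows that actions do not change under compactly supported homotopies in an exact manifold.

Third, let $H$ be smooth and compactly supported in $\RR^{2n}$. If $(-L/2,L/2)^{2n}$ contains its support, we can regard $H$ as a Hamiltonian on the torus $T_L=\RR^{2n}/L\ZZ^{2n}$. Rescaling to $T_1$ shows that its barcode and spectral invariant vary continuously with $L$. All finite endpoints lie in $\Spec(H)$, so the proof of Lemma \ref{l:iso} shows that both are independent of $L$. This defines $\cB$ and $c$ on $\RR^{2n}$, also for continuous Hamiltonians.

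\section{Transported flows can be smoothed}\label{s:smooth}

In this section $U$ is exact, $M$ is closed and monotone, and $h:U\to M$ is a topological symplectic embedding. For a compactly supported homeomorphism $\psi$ of $U$, let $h_*\psi$ be $h\psi h^{-1}$, extended by the identity.

\begin{lemma}\label{l:conv}
Let $e_k,e:O\to M$ be open topological embeddings of a manifold, with $e_k\to e$ locally uniformly. Every compact subset of $e(O)$ lies in $e_k(O)$ for large $k$, and $e_k^{-1}\to e^{-1}$ uniformly on it. For a compactly supported continuous function or homeomorphism $f$ of $O$, we have $(e_k)_*f\to e_*f$ uniformly. The convergence is uniform over compact families of $f$ with a common compact support.
\end{lemma}

\begin{proof}
Let $D$ be a small closed coordinate ball centered at $x\in O$. For large $k$, the sphere $e_k(\partial D)$ has the same nonzero degree as $e(\partial D)$ around each point of a fixed neighborhood of $e(x)$. That neighborhood therefore lies in $e_k(D)$. A finite covering gives the first assertion; compare \cite[Section 2]{CGZ26}. The others follow, because the sets $e_k(\supp f)$ eventually lie in one compact subset of $e(O)$.
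\end{proof}

\begin{proposition}\label{p:smooth}
Let $\psi^\sigma$, $\sigma\in[0,1]^m$, be a Hamiltonian family supported in an open set $V\subset U$. There are Hamiltonian families $\Psi_k^\sigma$ on $M$, supported in $h(V)$, with the following properties.
\begin{enumerate}[(a)]
\item $\Psi_k^\sigma\to h_*\psi^\sigma$ uniformly on $[0,1]^m\times M$.
\item The Hamiltonians of $\Psi_k$ converge uniformly to the push-forwards of those of $\psi$.
\end{enumerate}
Suppose moreover that $m=1$ and that $\psi^t=\psi_H^t$ fixes each point of a finite set $Z\subset V$ for all $t$. Let $\iota_k$ be symplectic embeddings of a neighborhood of $Z$ converging uniformly to $h$. Then we can also arrange:
\begin{enumerate}[(a)]
\setcounter{enumi}{2}
\item The Hamiltonian $G_k$ of $\Psi_k$ satisfies $G_{k,t}\circ\iota_k=H_t$ for large $k$, on a neighborhood of $Z$ independent of $k$ and $t$.
\end{enumerate}
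\end{proposition}

\begin{proof}
Take $Z=\emptyset$ if (c) is not required. Let $C\subset V$ be a compact set containing $Z$ and the supports of the Hamiltonians. Cover $C$ by open sets $O_1,\dots,O_p\Subset V$ such that $h|_{O_l}$ is a uniform limit of symplectic embeddings $h_{l,k}$. We arrange that each $z\in Z$ lies in the closure of only one $O_l$, and that $h_{l,k}=\iota_k$ for this $l$. Choose $\rho_l\in C_c^\infty(O_l)$ with sum $1$ near $C$. Each $\rho_l$ is constant near each point of $Z$.

We first fragment the family. Let $K^\sigma_s$ generate the path $s\mapsto\psi^{s\sigma}$. For any $N$, the map $\psi^\sigma$ is the composition of the time-one maps of
\[
L_s=N^{-1}K^\sigma_{(i-1+s)/N},\qquad i=1,\dots,N.
\]
For one such $L$, let $\theta_l^s$ be the flow of $(\rho_1+\dots+\rho_l)L$, with $\theta_0^s=\id$. Then $\psi_L^1$ is the product of the maps $(\theta_{l-1}^1)^{-1}\theta_l^1$. The $l$-th of these is generated by $(\rho_lL_s)\circ\theta_{l-1}^s$. For large $N$, this function is supported in a fixed compact subset of $O_l$. It depends smoothly on $\sigma$ and vanishes for $\sigma=0$. We obtain a factorization
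\[
\psi^\sigma=\psi_1^\sigma\cdots\psi_Q^\sigma
\]
into Hamiltonian families, with $\psi_i$ supported in some $O_{l(i)}$. All factors fix $Z$, since $dK_s^\sigma$ and the $d\rho_l$ vanish there. Set
\[
\Psi_k^\sigma=\big((h_{l(1),k})_*\psi_1^\sigma\big)\cdots\big((h_{l(Q),k})_*\psi_Q^\sigma\big).
\]
For large $k$ this family is supported in $h(V)$, and Lemma \ref{l:conv} gives (a). If $H_i$ generates $\psi_i$ in a given parameter direction, then $\psi$ is generated in that direction by
\begin{equation}\label{e:sum}
\sum_i H_i\circ(\psi_1\cdots\psi_{i-1})^{-1}.
\end{equation}
The corresponding formula for $\Psi_k$ converges term by term to the push-forward of \eqref{e:sum}. This proves (b).

For (c), let $z\in Z\cap O_l$. Choose a neighborhood $W'\Subset O_l$ of $z$ whose closure misses the closures of the other sets in the cover. There is a smaller neighborhood $W$ that all partial products $\psi_1^t\cdots\psi_i^t$ and their inverses send into $W'$. For large $k$, the set $\iota_k(W')$ misses $h_{l',k}(O_{l'})$ for every $l'\ne l$. So, at points of $\iota_k(W)$, the formula for $G_k$ involves only factors transported by $\iota_k$. It is therefore the push-forward of \eqref{e:sum} by $\iota_k$.
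\end{proof}

\begin{corollary}\label{c:homotopy}
Suppose that the flows of $H,H'\in C_c^\infty([0,1]\times U)$ are homotopic with fixed endpoints, through a Hamiltonian family supported in $U$. Then $\cB(h_*H)=\cB(h_*H')$.
\end{corollary}

\begin{proof}
Apply Proposition \ref{p:smooth} to the homotopy, with $m=2$. Smoothly parametrize the two routes from $(0,0)$ to $(1,1)$ along the boundary of the square. Restricting $\Psi_k$ to them gives two isotopies that are homotopic with fixed endpoints, through a family supported in $h(U)\ne M$. Their barcodes are equal. By (b), their Hamiltonians converge uniformly to time reparametrizations of $h_*H$ and $h_*H'$.
\end{proof}

\section{Low-energy cylinders cannot cross}\label{s:cross}

Fix a compatible almost complex structure $J_0$ on $M$, and measure lengths using its metric. We only use compatible structures $J$ with $\frac12|v|\le|v|_J\le2|v|$ for all tangent vectors $v$. This leaves enough freedom for transversality.

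Let $A_0,A_1\subset M$ be disjoint nonempty compact sets, and let $d>0$. We call a smooth Hamiltonian $G$ \emph{separated} if
\[
\dist(x,\psi_G^1(x))\ge d\qquad\text{for all }x\notin A_0\cup A_1.
\]
Put
\begin{equation}\label{e:hbar}
D=\dist(A_0,A_1),\qquad \nu=\frac{\min(d,D)}{20},\qquad \hbar=\frac{\nu D}{16}.
\end{equation}
These constants do not depend on $G$.

\subsection{An estimate after projection}

Given $G$, let $L\ge1$ bound the Lipschitz constants of the maps $\psi_G^1(\psi_G^t)^{-1}$. Choose $0<\tau\le\min(\frac12,L^{-2})$. Let $\beta:[0,1]\to[0,1]$ be smooth and nondecreasing, equal to $0$ near $0$ and to $1$ on $[\tau,1]$. Define
\[
\widehat G_t=\beta'(t)\,G_{\beta(t)}.
\]
This periodic Hamiltonian performs the whole isotopy during $[0,\tau]$. The shortness of that interval will absorb the constant $L$.

\begin{lemma}\label{l:cross}
Let $G$ be separated. Let $K_{s,t}$ and $J_{s,t}$ be independent of $s$ near each end of $\RR\times S^1$, and suppose that $|X_{K_{s,t}}-X_{\widehat G_t}|\le\nu$ everywhere. Then every one-periodic orbit of the two limiting Hamiltonians starts in $A_0$ or in $A_1$. If a solution of
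\[
\partial_su+J_{s,t}(\partial_tu-X_{K_{s,t}})=0
\]
connects an orbit starting in one of these sets to an orbit starting in the other, then its energy $\iint|\partial_su|_J^2$ is at least $\hbar$.
\end{lemma}

\begin{proof}
For a loop $x$, put $e=\dot x-X_{\widehat G}(x)$, and let $\|e\|$ be its $L^2$ norm. The path
\[
t\longmapsto\psi_G^1\big(\psi_G^{\beta(t)}\big)^{-1}(x(t)),\qquad 0\le t\le\tau,
\]
joins $\psi_G^1(x(0))$ to $x(\tau)$ with speed at most $L|e|$. Its length is at most $L\sqrt\tau\,\|e\|\le\|e\|$. On $[\tau,1]$ we have $e=\dot x$, and $x(1)=x(0)$. Hence
\begin{equation}\label{e:loop}
\dist\big(x(0),\psi_G^1(x(0))\big)\le2\|e\|,\qquad
\dist(x(t),x(0))\le\|e\|\quad\text{for }t\in[\tfrac12,1].
\end{equation}
Let $\chi=\min(1,\dist(\cdot,A_0)/D)$, and project loops to $[0,1]$ by
\[
\Pi(x)=2\int_{1/2}^1\chi(x(t))\,dt.
\]
Suppose that $\|e\|\le5\nu$. The first inequality in \eqref{e:loop} forces $x(0)\in A_0\cup A_1$. The second gives $\Pi(x)\le\frac14$ if $x(0)\in A_0$, and $\Pi(x)\ge\frac34$ if $x(0)\in A_1$. This applies to the limiting orbits, for which $\|e\|\le\nu$.

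Now put $m(s)=\Pi(u(s,\cdot))$ and $v(s)=\|\partial_su(s,\cdot)\|$. The equation gives $\|e\|\le4v(s)+\nu$ for the loop $u(s,\cdot)$. Thus $v>\nu$ on the set $Y=\{s:\frac14<m(s)<\frac34\}$. The function $m$ is locally Lipschitz, with $|m'|\le2v/D$, and it crosses the interval $(\frac14,\frac34)$. Therefore
\[
\iint|\partial_su|_J^2\ \ge\ \frac14\int_Yv^2\ \ge\ \frac{\nu D}{8}\int_Y|m'|\ \ge\ \frac{\nu D}{16}.\qedhere
\]
\end{proof}

\subsection{A continuation argument}

In the next statement, nothing is assumed about the orbits starting in $A_1$ for $0<r<1$.

\begin{proposition}\label{p:transfer}
Let $G^r$, $r\in[0,1]$, be a smooth family of separated Hamiltonians. Let $q=(a,a',b,b')$ be a window with $b'-a<\hbar$ that avoids $\Spec(G^0)\cup\Spec(G^1)$. Assume the following.
\begin{enumerate}[(i)]
\item For every $r$, the window avoids the actions of the capped orbits of $G^r$ starting in $A_0$.
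\item Every capped orbit of $G^1$ starting in $A_1$, with action in $[a,b']$, is nondegenerate of index different from $j$.
\end{enumerate}
If $N_j(G^0,q)=0$, then $N_j(G^1,q)=0$.
\end{proposition}

\begin{proof}
Use one function $\beta$ for the whole family. By compactness and the discreteness of $\Gamma$, there is $\epsilon>0$ such that the actions in (i) stay at distance greater than $4\epsilon$ from the entries of $q$. Choose a fine partition $0=r_0<\dots<r_N=1$ and nondegenerate Hamiltonians $K_i$, so $C^\infty$-close to $\widehat G^{r_i}$ that:
\begin{itemize}
\item $|K_i-K_{i+1}|<\epsilon$, and both $X_{K_i}$ and $X_{K_{i+1}}$ are within $\nu$ of $X_{\widehat G^{r_i}}$;
\item the capped orbits of $K_i$ starting in $A_0$ have actions at distance greater than $3\epsilon$ from the entries of $q$;
\item $q$ avoids the spectra of $K_0$ and $K_N$, with $N_j(K_0,q)=N_j(G^0,q)$ and $N_j(K_N,q)=N_j(G^1,q)$;
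\item $K_N$ has no capped orbit of index $j$ starting in $A_1$ with action in $[a,b']$.
\end{itemize}

Let $I$ be $(a,b)$ or $(a',b')$, or a translate of one of them. Write
\[
CF^I(K_i)=C_i^I\oplus E_i^I,
\]
where the summands are spanned by the orbits starting in $A_0$ and in $A_1$, respectively. The differential counts cylinders of energy less than the length of $I$, hence less than $\hbar$. By Lemma \ref{l:cross}, this is a direct sum of complexes.

Linear interpolation gives continuation maps $CF^I(K_i)\to CF^{I+\epsilon}(K_{i\pm1})$. Going there and back is chain homotopic to the natural map $CF^I(K_i)\to CF^{I+2\epsilon}(K_i)$. These maps and homotopies can be defined using only convex combinations of the two Hamiltonians. The energy of a solution exceeds its drop in action by at most $\epsilon$ for the maps, and by at most $2\epsilon$ for the homotopies. So every solution counted again has energy less than the length of $I$. By Lemma \ref{l:cross}, the maps and homotopies respect the decomposition.

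For $I=(a,b)$ or $(a',b')$, the natural maps identify $C_i^I$, $C_i^{I+\epsilon}$ and $C_i^{I+2\epsilon}$, because these complexes have the same generators. Continuation therefore gives isomorphisms $H_j(C_i^I)\cong H_j(C_{i+1}^I)$. They intertwine the natural maps
\begin{equation}\label{e:outer}
H_j\big(C_i^{(a,b)}\big)\longrightarrow H_j\big(C_i^{(a',b')}\big).
\end{equation}
For $i=0$, the map \eqref{e:outer} is a direct summand of the map in \eqref{e:rank}, so it vanishes. Hence it vanishes for $i=N$. There it is the whole map in \eqref{e:rank}, since $E_N^I$ is zero in degree $j$.
\end{proof}

\section{Bars end in the spectrum}\label{s:proof}

Let $h:U\to M$ be as in Theorem \ref{t:spec}. A time-independent Hamiltonian is \emph{slow} if its flow has no nonconstant periodic orbit of period at most $1$. Every compactly supported smooth function becomes slow after multiplication by a small constant.

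\subsection{The case of admissible Hamiltonians}

\begin{definition}\label{d:adm}
Let $R:U\to[0,\infty)$ be nonzero, smooth, compactly supported and slow. Suppose that its critical points in $\{R>0\}$ form a finite set $Z_R$, contained in $\{R>2s\}$ for some $s>0$. A smooth Hamiltonian $H$ is \emph{admissible} for $(R,s)$ if:
\begin{enumerate}[(i)]
\item $H_t=R$ on $\{R\le2s\}$ for all $t$;
\item the fixed points of $\psi_H^1$ in $\{R>2s\}$ form a finite set $Z_H$, and each of them is nondegenerate and fixed by every $\psi_H^t$.
\end{enumerate}
\end{definition}

For such $H$, let $\mu(z)$ be the index of $z\in Z_H$ with its constant capping, and put
\[
\Sigma_j(H)=\Big\{\int_0^1H_t(z)\,dt-\w(\alpha)\ :\ z\in Z_H,\ \alpha\in\pi_2(M),\ \mu(z)-2c_1(\alpha)=j\Big\}.
\]
This set is finite, by monotonicity.

\begin{proposition}\label{p:adm}
If $H$ is admissible for $(R,s)$, then every endpoint of degree $j$ of $\cB(h_*H)$ lies in the closed set
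\[
S=\Sigma_j(H)\cup\big([0,\max R]+\Gamma\big).
\]
\end{proposition}

\begin{proof}
Suppose that $p\notin S$ is an endpoint of degree $j$, belonging to a bar of length $\ell\in(0,\infty]$.

\smallskip\noindent\emph{Choice of constants.}
Put
\[
A_0=M\setminus h(\{R>s\}),\qquad A_1=h(\{R\ge2s\}).
\]
The homeomorphism $h_*\psi_R^1$ has no fixed point in the compact set $h(\{s\le R\le2s\})$. So it moves every point of that set by at least $2d$, for some $d>0$. Define $\hbar$ by \eqref{e:hbar}, and choose $\delta>0$ with
\[
8\delta<\hbar,\qquad 6\delta<\ell,\qquad [p-5\delta,p+5\delta]\cap S=\emptyset.
\]
Next choose $0<2s_1<s_0<\min(s,\delta/8)$, and $r_0\in(0,1)$ with $r_0\max R<\delta/8$. Let $f$ be a smooth function with $0\le f'\le1$, equal to the identity on $[0,2s_1]$ and constant on $[s_0,\infty)$. Set $T=f\circ R$.

Then $0\le T<\delta/8$, and $T$ is constant near $Z_R\cup Z_H$. It Poisson commutes with $R$ and with every $H_t$. Both $R-T$ and $H-T$ are compactly supported in $V=\{R>s_1\}$.

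\smallskip\noindent\emph{Two families.}
Fix symplectic embeddings $\iota_k\to h$ of a neighborhood of $Z_R\cup Z_H$. Apply Proposition \ref{p:smooth} three times, always with these $\iota_k$:
\[
\begin{array}{c|c|c|c}
\text{Hamiltonian}&\text{supported in}&\text{finite set}&\text{approximating flow}\\ \hline
T&U&Z_R\cup Z_H&g_k^t\\
R-T&V&Z_R&\Theta_k^t\\
H-T&V&Z_H&\Lambda_k^t
\end{array}
\]
Using \eqref{e:product}, define smooth families of Hamiltonians $P_k^r$ and $Q_k^r$ by
\begin{align*}
\psi^t_{P_k^r}&=g_k^t\,\Theta_k^{rt},&&r\in[r_0,1],\\
\psi^t_{Q_k^r}&=g_k^t\,\Lambda_k^{rt}\,(\Theta_k^{rt})^{-1}\,\Theta_k^t,&&r\in[0,1].
\end{align*}
Then $P_k^1=Q_k^0$, and the flow of $Q_k^1$ is $g_k^t\Lambda_k^t$. All these flows converge, uniformly in $r$ and $t$, to the push-forwards of the corresponding flows on $U$. Moreover,
\begin{equation}\label{e:limits}
P_k^r\to h_*\big(T+r(R-T)\big),\qquad Q_k^1\to h_*H
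\end{equation}
uniformly.

The Hamiltonian $T+r(R-T)$ is a function of $R$ with derivative in $[r_0,1]$. Since $R$ is slow, the fixed points of its time-one map in $\{R>0\}$ are exactly the points of $Z_R$. On $h(\{R\le2s\})$, the time-one map of $Q_k^r$ converges to $h_*\psi_R^1$ for every $r$. We claim that the following hold for large $k$.

\begin{enumerate}[(1)]
\item Every $Q_k^r$ is separated.
\item In both families, a capped orbit that does not start in $A_1$ is a capped orbit of $g_k^t$, with the same action.
\item The capped orbits of $P_k^r$ starting in $A_1$ have actions in $[0,\max R]+\Gamma$.
\item The capped orbits of $Q_k^1$ starting in $A_1$ are nondegenerate, and those of index $j$ have actions in $\Sigma_j(H)$.
\item $\sup|P_k^{r_0}|<\delta/2$ and $\sup|Q_k^1-h_*H|<\delta/2$.
\end{enumerate}

Item (1) follows from the choice of $d$, and (5) from \eqref{e:limits}.

For (2), none of the limiting time-one maps has a fixed point in the compact set $h(\{s_1\le R\le2s\})$. The same is then true for large $k$, for all $r$. So a fixed point $x\notin A_1$ lies outside $h(V)$. There $\Theta_k^t$ and $\Lambda_k^t$ are the identity, and their Hamiltonians vanish. The orbit of $x$ is thus $g_k^t(x)$, and \eqref{e:product} shows that the actions agree.

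For (3), Proposition \ref{p:smooth}(c) gives a neighborhood $W$ of $Z_R$, independent of $k$ and $r$, on which $\iota_k$ conjugates the flow of $T+r(R-T)$ to that of $P_k^r$ and matches their Hamiltonians. By uniform convergence and Lemma \ref{l:conv}, all fixed points in $A_1$ lie in $\iota_k(W)$ for large $k$. They are therefore exactly the points $\iota_k(z)$ with $z\in Z_R$. Their orbits are constant, and with the constant capping their actions are $T(z)+r(R-T)(z)\in[0,\max R]$.

The same argument, with $H$ and $Z_H$, proves (4). The linearized flows are conjugate by $d\iota_k(z)$, so nondegeneracy and the index are preserved.

Fix such a $k$. The spectra of $g_k^t$ and of $Q_k^1$ are nowhere dense. Choose a window $q$ avoiding both, with
\begin{gather*}
a\in(p-4\delta,p-3\delta),\qquad a'\in(p-2\delta,p-\delta),\\
b\in(p+\delta,p+2\delta),\qquad b'\in(p+3\delta,p+4\delta).
\end{gather*}

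\smallskip\noindent\emph{Step A: from a small Hamiltonian to $R$.}
Compare $\cB(P_k^{r_0})$ with $\cB(0)$, using (5). Its finite bars are shorter than $\delta$. Its infinite bars start within $\delta/2$ of $\Gamma\subset S$, hence outside $(a',b)$. Every bar counted by $N_j$ is longer than $\delta$, so $N_j(P_k^{r_0},q)=0$.

By (2) and (3), the spectra of all the $P_k^r$ lie in a fixed closed set that $q$ avoids. Lemma \ref{l:iso}(i) gives $N_j(P_k^1,q)=0$.

\smallskip\noindent\emph{Step B: from $R$ to $H$.}
We have $Q_k^0=P_k^1$ and $b'-a<8\delta<\hbar$. By (1), (2) and (4), Proposition \ref{p:transfer} applies to the family $Q_k^r$. Hence $N_j(Q_k^1,q)=0$.

On the other hand, by (5), the bar of $\cB(h_*H)$ with endpoint $p$ is matched to a bar of $\cB(Q_k^1)$ whose endpoints differ by less than $\delta/2$. That bar has an endpoint of degree $j$ in $(a',b)$. Its other end is more than $5\delta$ from $p$, so it lies outside $[a,b']$. Thus $N_j(Q_k^1,q)\ge1$, a contradiction.
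\end{proof}

\subsection{The general case}

For any nonempty compact $C\subset U$, there are $R$ and $s$ as in Definition \ref{d:adm} with
\begin{equation}\label{e:R}
C\cup Z_R\subset\{R>3s\}.
\end{equation}
Indeed, take a Morse function $m$ on $U$ with compact superlevel sets, and a regular value $m_0<\min_Cm$. Compose $m$ with a smooth function that vanishes on $(-\infty,m_0]$ and has positive derivative elsewhere. Multiply by a small constant, and then take $s$ small.

\begin{proof}[Proof of Theorem \ref{t:spec}]
Write $\supp H$ for the projection to $U$ of the support of $H$. The one-periodic orbits in $\supp H$ form a compact set of contractible loops. So there is a compact $C\supset\supp H$ in which they all contract. Choose $R$ and $s$ satisfying \eqref{e:R}. For small $\eta>0$, put
\[
H^\eta=H+\eta R+K^\eta.
\]
Here $K^\eta$ is a perturbation supported in $\{R>3s\}$, tending to $0$ in $C^\infty$, that makes the fixed points in this set nondegenerate. There are no fixed points in $\{0<R\le3s\}$, so those in $\{R>0\}$ form a finite set $\{z_1,\dots,z_N\}$.

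As $\eta\to0$, their orbits accumulate on orbits of $H$ in $\{R\ge3s\}$, and their actions accumulate in $\Spec(H)$. Each limiting orbit is constant or contracts in $C$. So for small $\eta$, the orbits of the $z_i$ contract in $V_1=\{R>2s\}$.

We now make these orbits constant. Together they form a loop in the space of ordered configurations of $N$ distinct points of $V_1$. The diagonals in $V_1^N$ have codimension $2n\ge4$, so this loop is contractible by general position. Let $z_i^{t,r}$ be a smooth homotopy of based loops of configurations, from the given loop at $r=0$ to the constant loop at $r=1$. Choose a smooth family of functions $L^{t,r}$, supported in a compact subset of $V_1$ and vanishing for $t=0,1$, with
\[
X_{L^{t,r}}(z_i^{t,r})=\partial_rz_i^{t,r}.
\]
Let $\chi^{t,r}$ be their flow in the variable $r$, starting from the identity. Then $\chi^{t,r}\psi^t_{H^\eta}$ is a homotopy with fixed endpoints. It ends at an isotopy that fixes every $z_i$. The Hamiltonian $H'$ of this isotopy equals $\eta R$ outside $V_1$, so it is admissible for $(\eta R,\eta s)$.

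The points $z_i$ have the same actions for $H'$ and for $H^\eta$. By Corollary \ref{c:homotopy} and Proposition \ref{p:adm}, all finite endpoints of $\cB(h_*H^\eta)$ lie in
\[
\big(\Spec(H^\eta)\cup[0,\eta\max R]\big)+\Gamma.
\]
Let $\eta\to0$. The barcodes converge to $\cB(h_*H)$, and $\Spec(H)+\Gamma$ is a closed set containing $\Gamma$. The theorem follows.
\end{proof}

\subsection{Conclusion of Theorems \ref{t:main} and \ref{t:barcode}}

We first obtain an energy--capacity inequality, with the dynamics measured in the source and the energy in the target.

\begin{corollary}\label{c:energy}
Let $U$ be exact, let $M$ be closed and aspherical, and let $h:U\to M$ be a topological symplectic embedding. Let $H\in C_c^\infty(U)$ be nonnegative, slow, and equal to its maximum on a nonempty open set. Then $c(h_*H)=\max H$. In particular, every Hamiltonian diffeomorphism displacing $h(\supp H)$ has Hofer norm at least $\max H$.
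\end{corollary}

\begin{proof}
For $t\in(0,1]$, Theorem \ref{t:spec} and (C1) show that $c(t\,h_*H)/t$ is a critical value of $H$. By Sard's theorem, this continuous function of $t$ is constant. There is a smooth function $b$ on $M$ with $0\le b\le h_*H$ and $\max b=\max H$. By (C1) and (C2), the constant is $\max H$. The last assertion is (C3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
For $0<m<a$, there is a smooth function $f$ on $[0,a]$, equal to $m$ near $0$ and to $0$ near $a$, with values in $[0,m]$ and with $-1<f'<0$ wherever $0<f<m$. We call $f(\pi|z|^2)$ a \emph{bump of height $m$} on $B(a)$. It is slow, its critical values are $0$ and $m$, and its Hessian vanishes at each critical point.

(i) Let $h:B(a)\to Z(A)$ be given, and let $H$ be a bump of height $m<a$. The compact set $h(\supp H)\subset Z(A)$ is displaced by a compactly supported Hamiltonian isotopy of Hofer length at most $A$. Restrict $h$ to a smaller ball containing $\supp H$, and place its image and the isotopy in a large torus $T_L$. Corollary \ref{c:energy} gives $m\le A$. Hence $a\le A$.

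(ii) Let $U=B(a_1)\sqcup B(a_2)$, and let $h:U\to\CP^n$ be given. Let $H_i$ be a bump of height $m_i<\min(a_i,A)$ on the $i$-th ball. We claim that
\begin{equation}\label{e:twoball}
c\big(h_*(H_1-tH_2)\big)\in\{m_1,-tm_2\}\cup A\ZZ\qquad\text{for }t\in[0,1].
\end{equation}
Put $K=H_1-tH_2$, and choose $R$ and $s$ satisfying \eqref{e:R} for $C=\supp K$. Perturb $K+\eta R$ inside $\{R>3s\}$ to a time-independent function $K^\eta$ that is Morse there, with $K^\eta\to K$ in $C^\infty$.

For small $\eta$, the function $K^\eta$ is slow. Otherwise, nonconstant orbits of period at most $1$ would accumulate at a critical point of $K$. Near such a point the vector fields $X_{K^\eta}$ have arbitrarily small Lipschitz constant. This is impossible, since a nonconstant periodic orbit of a $\lambda$-Lipschitz vector field in Euclidean space has period at least $2\pi/\lambda$ \cite{Yo69}. The critical points of $K^\eta$ also have small Hessians. Thus $K^\eta$ is admissible for $(\eta R,\eta s)$, and $0\le\mu(z)\le2n$ for all $z\in Z_{K^\eta}$.

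On $\CP^n$ we have $2c_1(\alpha)\in(2n+2)\ZZ$, so $\mu(z)-2c_1(\alpha)=2n$ forces $\alpha=0$. By Proposition \ref{p:adm} with $j=2n$, the number $c(h_*K^\eta)$ is a critical value of $K^\eta$ or lies in $[0,\eta\max R]+A\ZZ$. Letting $\eta\to0$ proves \eqref{e:twoball}.

By (C1) and (C2), we have $0<c(h_*H_1)\le m_1<A$. So \eqref{e:twoball} gives $c(h_*H_1)=m_1$. The other values allowed by \eqref{e:twoball} stay a definite distance from $m_1$, and continuity in $t$ gives $c(h_*(H_1-H_2))=m_1$. By symmetry, $c(h_*(H_2-H_1))=m_2$. Now (C4) yields $m_1+m_2\le A$. Hence $\min(a_1,A)+\min(a_2,A)\le A$. Both terms are positive, so $a_1+a_2\le A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:barcode}]
By continuity we may assume that $H$ is smooth. We may also assume that $U$ is star-shaped about $0$. Choose an open set $U'\Subset U$ containing all segments from $0$ to $\supp H$. Every one-periodic orbit of $H$ in $U'$ contracts in $U'$. For $t\in(0,1]$, the map
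\[
h_t(x)=t^{-1}h(tx)
\]
is a topological symplectic embedding of $U$, and $h_1=h$.

Let $B$ be a ball centered at $0$ that contains $\overline{U'}$. Choose $t_0>0$ so small that $h$ is defined on $t_0B$ and is a uniform limit of symplectic embeddings there. The formula for $h_{t_0}$ then makes sense on $B$, where it is a uniform limit of symplectic embeddings $e_k:B\to\RR^{2n}$. By rescaling and the connectedness of the affine symplectic group, each $e_k$ is joined to the inclusion through symplectic embeddings of $B$. Along this path, the push-forward of $H$ has constant spectrum. Lemma \ref{l:iso}(ii) shows that $(e_k)_*H$ and $H$ have the same barcode and spectral invariant. By Lemma \ref{l:conv}, so do $(h_{t_0})_*H$ and $H$.

For $t\in[t_0,1]$, the sets $h_t(U')$ lie in one bounded set, which we place in a large torus. By Lemma \ref{l:conv}, the path $t\mapsto(h_t)_*H$ is continuous for the uniform norm. By Theorem \ref{t:spec}, all finite endpoints of its barcodes lie in the closed nowhere dense set $\Spec(H)$. Lemma \ref{l:iso}(ii) now gives $\cB(h_*H)=\cB(H)$ and $c(h_*H)=c(H)$.

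Finally, $h_*$ is a bijection from $C_c^0([0,1]\times V)$ to $C_c^0([0,1]\times h(V))$, so the spectral capacities agree.
\end{proof}

\section{Further discussion}\label{s:further}

\subsection{Global approximation}

We have not decided whether inclusion (2) is an equality. Theorem \ref{t:barcode} shows that, on a star-shaped domain, the barcodes of transported Hamiltonians cannot distinguish the two classes. A weaker form of the problem already seems interesting.

\begin{question}
Let $h:B(a)\to\RR^{2n}$ be a topological symplectic embedding. Does $h(B(a))$ contain a smooth symplectic copy of $B(a')$ for every $a'<a$?
\end{question}

\subsection{Other capacities}

The Hamiltonians produced by Proposition \ref{p:smooth} depend on time even when $H$ does not. For this reason, our argument does not directly apply to invariants that use the rotation of loops.

\begin{question}
Do symplectic homeomorphisms of $\RR^{2n}$ preserve the higher Ekeland--Hofer capacities?
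\end{question}

\subsection{Closed manifolds}

Theorem \ref{t:spec} locates the endpoints of the bars. To identify how they are paired, we deformed $h$ by dilations, and a closed manifold offers no such deformation. It remains to be seen whether a symplectic homeomorphism between closed symplectic manifolds preserves barcodes. This is a test case for the question of Cristofaro-Gardiner and Zhang \cite{CGZ26} on extending pseudoholomorphic curve theory to topological symplectic manifolds.

\end{document}
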